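# Universal conductance in a quenched Fermi gas without exact solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spinless fermions on a ring with a convex repulsive pair potential such as $g|x|^{-s}$, $s>2$, at arbitrary density and coupling. The gas starts in the ground state with chemical potentials differing by $\mu$ on the two halves of the ring, and evolves under its translation invariant Hamiltonian. Time and length tend to infinity proportionally at fixed $\mu$, and only afterwards is $\mu$ taken small. We prove that the domain wall splits into two sound fronts, between which the current is $I=K\mu e^2/h+o(\mu)$, with $K$ the Luttinger parameter defined by the compressibility. Up to an energy density $o(\mu^2)$, the evolved state is a ground state with effective chemical potentials $\mu_\pm$ for right- and left-movers. The Landauer conductance $I/(\mu_+-\mu_-)$ tends to $e^2/h$. This confirms, for these gases, a conjecture of Langmann, Lebowitz, Mastropietro and Moosavi. The proof uses no integrability, weak coupling or ergodic hypothesis.

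## 1. Introduction

One can probe transport in an isolated one-dimensional system by preparing it with chemical potentials $\mu_L$ and $\mu_R$ on its two sides, removing the bias, and watching the junction. For free fermions at zero temperature a current-carrying state spreads from there [2]. Langmann, Lebowitz, Mastropietro and Moosavi [1] solved this problem for the Luttinger model. If the interaction is unchanged by the quench, their result is

$$I=K\,\frac{e^2}{h}(\mu_L-\mu_R)=\frac{e^2}{h}(\mu_+-\mu_-).\tag{1.1}$$

Here $K$ is the Luttinger parameter [3], and $\mu_\pm$ are the effective chemical potentials of right- and left-movers in the final state. The first equality agrees with linear response [4]. The second says that the Landauer conductance is universal, as in [5]. The authors of [1] conjectured that this universality does not depend on exact solvability.

In the Luttinger model the density and current obey closed linear equations. In an ordinary gas the equation for the current contains the stress, which is not a function of conserved quantities. At fixed bias the quench releases an energy proportional to time, and one must decide where it goes. Conservation laws do not settle this, since a second slow mode, as in a mixture of two gases, would change the current.

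Earlier rigorous work avoids this difficulty in several ways. Exact solutions have been extended to conformal field theories [6]. For weakly interacting lattice fermions, renormalization group methods give the Luttinger relations in equilibrium [7]. The closest dynamical result is due to Porta, Scola and Singh [8]. They justify linear response for such fermions under a slowly varying potential whose amplitude vanishes like the inverse length and time scales. At fixed amplitude, derivations of Euler equations for non-integrable systems add noise [9] or assume ergodicity [10]. Linearized Euler equations are known on an abstract space of conserved quantities [11], which remains to be identified. For integrable systems the problem is described by generalized hydrodynamics [12], recently proved for the classical Toda lattice [13].

In this paper we prove (1.1), to first order in the bias, for a class of continuum Fermi gases with no known exact solution. It includes the dipolar gas, $V(x)=g|x|^{-3}$, studied numerically in [14]. The bias stays fixed while length and time diverge, so a macroscopic number of particles crosses the junction. To our knowledge, this is the first proof of (1.1) in this regime without exact solvability.

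The main step is static. We show that the ground state can be compressed, at essentially minimal second-order cost, by a dilation combined with a local rearrangement of the particles. We then apply this deformation to the evolving state. The first-order change of its energy is a time derivative, and the variational principle forces the stress to equal the ground state pressure to leading order. The use of a time derivative recalls Varadhan's non-gradient method [15]. The static step uses log-concavity of ground states [16] and the Helffer–Sjöstrand operator [17], whose link to homogenization was found by Naddaf and Spencer [18]. For uniformly convex lattice fields, the analogous second-derivative formula is due to Armstrong and Wu [19]. A gas is not uniformly convex. Instead we show that the ground state diffusion preserves the order of gap configurations, and adapt the invariant density argument of Papanicolaou and Varadhan [20].

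Sec. 2 gives the model and the results. Secs. 3 and 4 treat the ground state on a ring and its thermodynamic limit. Sec. 5 constructs the rearrangement, and Sec. 6 treats the quench. Sec. 7 contains concluding remarks, and Appendix A proves the local density approximation that we need.

## 2. Formulation and results

We set $\hbar$, the mass and the charge equal to one, so that $e^2/h=1/2\pi$. Consider an odd number $N$ of spinless fermions on a ring of length $L$. Label the positions so that $x_1<\dots<x_N<x_1+L$, and put $x_{i+N}=x_i+L$. A wave function is determined by its values on these ordered configurations, where it is invariant under $x_i\to x_{i+1}$. The Hamiltonian is

$$H=T+U,\qquad T=-\frac12\sum_{i=1}^N\partial_i^2,\qquad U=\sum_{i=1}^NU_i,\qquad U_i=\sum_{j>i}V(x_j-x_i).\tag{2.1}$$

We assume that $V$ is smooth on $(0,\infty)$ and that, for some $s>2$ and $c>0$,

$$|V^{(k)}(x)|\le C_kx^{-s-k}\ \ (k\ge0),\qquad V''(x)\ge cx^{-s-2},\qquad V'''(x)\le0.\tag{2.2}$$

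Then $V$ and $-xV'$ are positive and comparable to $x^{-s}$. For any $N$, let $E_N(L)$ be the lowest energy on ordered configurations, and put $e_N(\ell)=E_N(N\ell)/N$.

**Theorem 2.1.** *The limit $e(\ell)=\lim_N e_N(\ell)$ exists for all $\ell>0$. It is twice continuously differentiable, and $e''>0$.*

Fix a density $\rho_0=1/\ell_0$ and take $L=N\ell_0$. With the energy density $\varepsilon(\rho)=\rho\,e(1/\rho)$, define the sound velocity, the Fermi velocity and the Luttinger parameter by

$$v^2=\rho_0\varepsilon''(\rho_0)=\ell_0^2e''(\ell_0),\qquad v_F=\pi\rho_0,\qquad K=v_F/v.$$

Let $W$ be Riemann integrable on $\mathbb R/\mathbb Z$, with mean zero. The initial state is the ground state of $H-\mu\sum_iW(x_i/L)$. It evolves under $H$, and $\langle\cdot\rangle_t$ denotes expectation at time $t$. With $\rho(x)=\sum_i\delta(x-x_i)$ and $j(x)=\frac12\sum_i\{\delta(x-x_i),p_i\}$, put

$$R_L(x,\tau)=\langle\rho(Lx)\rangle_{\tau L}-\rho_0,\qquad I_L(x,\tau)=\langle j(Lx)\rangle_{\tau L}.$$

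We write $A\simeq B$ if $\lim_{\mu\to0}\limsup_{N\to\infty}|A-B|=0$. Set $W^\pm=W(x\mp v\tau)$ and

$$R=\frac{K}{2\pi v}(W^++W^-),\qquad I=\frac{K}{2\pi}(W^+-W^-).\tag{2.3}$$

**Theorem 2.2.** *For every $\tau>0$ and every Riemann integrable $\varphi$,*

$$\frac1\mu\int\varphi R_L\,dx\simeq\int\varphi R\,dx,\qquad \frac1\mu\int\varphi I_L\,dx\simeq\int\varphi I\,dx.$$

*Moreover, $\mu^{-1}\int_0^\tau I_L(x,\tau')\,d\tau'\simeq\int_0^\tau I(x,\tau')\,d\tau'$ at every point $x$.*

As in [1], define chiral densities by $\rho=\rho_++\rho_-$ and $j=v_F(\rho_+-\rho_-)$. This normalization does not involve $V$: moving one fermion from the left Fermi point to the right one changes $\int\rho_\pm$ by $\pm1$. For Riemann integrable $a_\pm$ with $\int(a_++a_-)=0$, let

$$H[a]=H-\mu\sum_\pm\int_0^La_\pm(x/L)\rho_\pm(x)\,dx.$$

**Theorem 2.3.** *For every $\tau>0$,*

$$\frac{\langle H[a]\rangle_{\tau L}-\inf\operatorname{spec}H[a]}{\mu^2L}\simeq\frac{K}{8\pi v}\int(a_++a_--W^+-W^-)^2dx+\frac1{8\pi v_F}\int(a_+-a_--2\pi I)^2dx.$$

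Thus the evolved state is a ground state of $H[a]$, up to an energy density $o(\mu^2)$, for exactly one pair $a_\pm$, up to null sets. We call $\mu_\pm=\mu a_\pm$ the effective chemical potentials, measured from the equilibrium value.

For a domain wall, take $W=\frac12$ on $(-\frac12,0)$ and $W=-\frac12$ on $(0,\frac12)$, so that $\mu=\mu_L-\mu_R$. For $v\tau<\frac14$, the region $|x|<v\tau$ then has density $\rho_0+o(\mu)$, current $K\mu/2\pi+o(\mu)$ and $\mu_\pm=\pm K\mu/2$. In particular, for $t=\tau L$,

$$\frac1{\mu_+-\mu_-}\cdot\frac1t\int_0^t\langle j(0)\rangle_{t'}\,dt'\simeq\frac1{2\pi}=\frac{e^2}{h},\tag{2.4}$$

whatever the interaction and the density.

**Remark 2.4.** In [1], $L\to\infty$ precedes $t\to\infty$. Here $t=\tau L$, with $\tau$ as small as one wishes. Also, [1] reads $\mu_\pm$ off the two-point function and justifies this by comparison with a ground state of the form above. We use the ground state property itself as the definition.

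## 3. The ground state on a ring

Let $r_k=x_{k+1}-x_k$, $k\in\mathbb Z/N\mathbb Z$, be the gaps, and write $(DX)_k=X_{k+1}-X_k$. The ground state $\Omega=e^{-\Theta}$ is positive and depends only on $r$. Since $L=\sum_kr_k$, the ground states for all $L$ define one function $\Theta$ on $(0,\infty)^N$. It is smooth, by rescaling to a fixed $L$, perturbation theory and elliptic regularity.

On functions of $r$ we have $\partial_j=\partial/\partial r_{j-1}-\partial/\partial r_j$. The symbols $\nabla$ and $\Delta$ refer to these derivatives, which leave $L$ fixed. Unadorned brackets and norms refer to the probability measure $\nu_N=\Omega^2dr$ at $L=N\ell$. The translate of a function $f$ by $n$ sites is $f_n$. Constants are uniform in $N$, and in $\ell$ on compact subsets of $(0,\infty)$.

Put

$$b_j=\partial_j\Theta,\qquad M_{ij}=\partial_ib_j,\qquad n_{kj}=\frac{\partial b_j}{\partial r_k},\qquad A_{lk}=n_{k,l+1}-n_{kl}.$$

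Then $M_{ij}=n_{i-1,j}-n_{ij}$ and $\sum_jM_{ij}=\sum_jn_{kj}=\sum_lA_{lk}=0$.

### A. Convexity, monotonicity and moments

**Lemma 3.1.** *(a) $M\ge0$ as a matrix. (b) $M_{ij}\le0$ for $i\ne j$. (c) $A_{lk}\le0$ for $l\ne k$.*

*Proof.* Call a function $\Phi(r)$ admissible if (a)–(c) hold with $\Phi$ in place of $\Theta$. Property (b) says that the drift $-\nabla\Phi$ is cooperative in the positions. Property (c) says that the induced drift $-D\nabla\Phi$ is cooperative in the gaps. Sums of admissible functions are admissible.

The potential $U$ has (a) and (b) because $V''\ge0$. On the infinite line, $\partial_j\partial U/\partial r_k$ equals $\sum_{i\le k}V''(x_j-x_i)$ for $j>k$, and $-\sum_{i>k}V''(x_i-x_j)$ for $j\le k$. Both expressions decrease in $j$, since $V'''\le0$. Summing over the periodic images of $k$ gives (c).

Set $U=\infty$ on unordered configurations. Let $\Phi=tU+\Phi_0$, with $\Phi_0$ finite, smooth and admissible, and define

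$$e^{-\Phi_1(x)}=\int_{\mathbb R^N}e^{-\Phi(y)-|y-x|^2/2t}\,dy,$$

where $y$ has the same $L$ as $x$. Then $\Phi_1$ is finite and smooth, and it has (a) by Prékopa's theorem that marginals of log-concave functions are log-concave [16]. The vector $x-t\nabla\Phi_1(x)$ is the equilibrium mean of

$$dY=-\big(\nabla\Phi(Y)+(Y-x)/t\big)\,dt'+\sqrt2\,dB.$$

The repulsion keeps $Y$ ordered, and strict convexity gives convergence to equilibrium. Drive two copies, for $x$ and $x'$, by the same Brownian motion, and use the comparison theorem for cooperative differential equations. By (b), the order $Y\le Y'$ persists if $x\le x'$ and $L=L'$. By (c), the componentwise order of the gaps persists if $r\le r'$. Hence $x-t\nabla\Phi_1(x)$ is monotone in both orders, which gives (b) and (c) for $\Phi_1$.

Iterating from $\Phi_0=0$ produces the Riemann sum approximations in the Feynman–Kac formula for $e^{-tH}1$. These converge pointwise, and the normalized $e^{-tH}1$ converges to $\Omega$ as $t\to\infty$. Gradients of convex functions converge with the functions, so all three properties pass to $\Theta$. ∎

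**Lemma 3.2.** *We have $e_N(\ell)\le C$, and $\langle r_0^p\rangle\le C_p$ for every real $p$.*

*Proof.* A trial state with the particles in separated intervals bounds $e_N$. The law of $r_0$ is log-concave with mean $\ell$, which settles $p>0$. For $p<0$ we first show that

$$H\ge E_N(L)+V(r_0)-C\quad\text{on states supported in }\{r_0\le1\}.\tag{3.1}$$

Drop $V(r_0)$ and the relative kinetic energy of particles $0$ and $1$, and fix $r_0$. Move these two particles symmetrically to a distance in $[1,2]$, with a fixed smooth wave function for that distance. Move all the others away from them by $1$. No gap decreases, so we obtain a state on the ring of length $L+2$ at a cost $O(1)$. By scaling, $E_N(L)\le E_N(L+2)+C$, and (3.1) follows.

For Lipschitz $\phi(r_0)$, the state $\phi\Omega$ has $(H-E_N)$-expectation $\langle\phi'^2\rangle$. Hence $\langle(V(r_0)-C)\phi^2\rangle\le\langle\phi'^2\rangle$ if $\phi$ vanishes for $r_0>1$. Take $\phi=\max(r_0,a)^{p/2}$ times a cutoff, and let $a\to0$. The claim follows because $V(r)\gg r^{-2}$ near zero. ∎

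By Jensen's inequality, for every finite $p\ge1$,

$$\|V^{(k)}(x_m-x_0)\|_{L^p}\le Cm^{-s-k},\qquad \|1/V''(r_0)\|_{L^p}\le C.\tag{3.2}$$

For fixed $N$, elliptic estimates also show that $\Omega$ and its derivatives vanish to infinite order at the boundary.

### B. The operator on vector fields

Define operators on functions and on $\mathbb R^N$-valued fields by

$$\mathcal L=\Omega^{-1}(H-E_N)\Omega=-\tfrac12\Delta+b\cdot\nabla,\qquad \mathbf L=\mathcal L+M.$$

Both are essentially self-adjoint on $C_c^\infty$. Indeed, suppose that $\psi\in L^2(dr)$ solves $(H+M+1)\psi=0$. Then

$$\int(U+1)\theta^2|\psi|^2\le\frac12\int|\nabla\theta|^2|\psi|^2$$

for compactly supported Lipschitz $\theta$. So the mass $m(a)$ of $\psi$ on $\{a<\min_kr_k<2a\}$ obeys $m(2a)\le Ca^{s-2}m(a)$. It therefore decays faster than any power of $a$, and the same inequality gives $\psi=0$. The scalar case is identical. Consequently an $L^2$ function belongs to the domain whenever its distributional image is in $L^2$.

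Differentiating $U=E_N+\frac12|b|^2-\frac12\operatorname{div}b$ gives

$$\mathcal Lb=\nabla U,\qquad \mathcal LM+M^2=U'',\qquad \nabla\mathcal L=\mathbf L\nabla.$$

For $X\in C_c^\infty$, integration by parts gives

$$2\langle\mathcal LX\cdot MX\rangle=\sum_j\langle\partial_jX\cdot M\partial_jX\rangle+\langle X\cdot(\mathcal LM)X\rangle.$$

Hence, on the whole domain of $\mathbf L$,

$$\|\mathbf LX\|^2=\mathcal B(X):=\|\mathcal LX\|^2+\sum_j\langle\partial_jX\cdot M\partial_jX\rangle+\langle X\cdot U''X\rangle.\tag{3.3}$$

All three terms are nonnegative, and $X\cdot U''X\ge\sum_kV''(r_k)(DX)_k^2$. Thus $\mathbf L$ is invertible on fields whose components sum to zero. By duality, for any constant $c$,

$$\|\mathbf L^{-1}\nabla F\|^2\le\sum_k\Big\langle\frac{(\partial F/\partial r_k-c)^2}{V''(r_k)}\Big\rangle.\tag{3.4}$$

For $F$ of mean zero we also have

$$2\langle F\,\mathcal L^{-1}F\rangle=\|\mathbf L^{-1}\nabla F\|^2,\qquad 2\langle FG\rangle=\langle\mathbf L^{-1}\nabla F\cdot\nabla G\rangle.$$

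For a constant vector $\xi$, the identity $\mathcal L(\xi\cdot b)=\xi\cdot\nabla U$ gives $\|M\xi\|^2=\langle\bar\xi\cdot U''\xi\rangle$. Therefore $\|M_{00}\|\le C$. Since $\langle b_0^4\rangle=\frac32\langle b_0^2M_{00}\rangle$, also $\langle b_0^4\rangle\le C$. Taking $\xi_j=e^{ikj}$ and using (3.2) and Lemma 3.1(b), we find

$$\sum_j\langle|M_{0j}|\rangle(1-\cos kj)\le C|k|.$$

Average this over the allowed momenta $|k|\le2\pi/m$. Translation invariance gives $\langle A_{l0}\rangle=\langle M_{0l}\rangle$, so

$$\sum_{|l|>m}\langle|M_{0l}|+|A_{l0}|\rangle\le C/m,\tag{3.5}$$

where $|l|$ is the distance on the ring. Finally, by Lemma 3.1(c), $n_{0j}$ is nonincreasing in $j=1,\dots,N$. It sums to zero, so $n_{01}\ge0\ge n_{00}$, and

$$|n_{0j}|\le A_{00}=n_{01}-n_{00}\le M_{00}+M_{11}.\tag{3.6}$$

### C. Response to dilations and local perturbations

After rescaling, the Hamiltonian on the ring of length $(1+\lambda)L$ is $H_\lambda=(1+\lambda)^{-2}T+U((1+\lambda)r)$. Put

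$$S=2U+\sum_kr_k\frac{\partial U}{\partial r_k},\qquad \omega=\sum_kr_k\frac{\partial\Theta}{\partial r_k}.$$

At $\lambda=0$ we have $(\partial_\lambda H_\lambda)\Omega=(S-2E_N)\Omega$. The first-order change of the ground state is $-(\omega-\langle\omega\rangle)\Omega$. Perturbation theory gives

$$\nabla\omega=\mathbf L^{-1}\nabla S,\qquad N\ell^2e_N''=\langle\partial_\lambda^2H_\lambda\rangle-\|\nabla\omega\|^2.$$

Extend $\mathcal B$ to fields $Z=x+X$ by reading $\mathcal Lx$ as $b$, $\partial_jx$ as the $j$th unit vector, and $Z\cdot U''Z$ as $\sum_{i=1}^N\sum_{j>i}V''(x_j-x_i)(Z_j-Z_i)^2$. Integration by parts, with $\mathcal Lb=\nabla U$ and $\langle\operatorname{tr}M\rangle=2\|b\|^2$, yields

$$\mathcal B(x+X)=\langle\partial_\lambda^2H_\lambda\rangle+2\langle\nabla S\cdot X\rangle+\|\mathbf LX\|^2.$$

Thus $N\ell^2e_N''=\min_X\mathcal B(x+X)$, attained at $X=-\mathbf L^{-1}\nabla\omega$. For this $X$ put $z=r+DX$. Then

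$$\langle z_0\rangle=\ell,\qquad \langle V''(r_0)z_0^2\rangle\le\ell^2e_N''\le C,\qquad \|\nabla\omega\|^2\le CN.\tag{3.7}$$

With (3.2), this gives $e_N''\ge c>0$ and $\langle|z_0|^{3/2}\rangle\le C$. Since $(\mathcal L+A)r=D\nabla\omega$ and $(\mathcal L+A)DX=D\mathbf LX$, we also have

$$(\mathcal L+A)z=0.\tag{3.8}$$

Let $\mathcal D$ be the algebra spanned by $1$ and the smooth compactly supported functions of finitely many gaps. Let $\mathcal D_0$ be the span of those whose variables form an interval containing $r_{-1}$ and $r_0$.

**Lemma 3.3.** *Let $f\in\mathcal D$. With constants depending on $f$:*

(i) *if a state $\Phi$ has $\langle H\rangle_\Phi\le E_N+\gamma N$, then $\big|N^{-1}\sum_n\langle f_n\rangle_\Phi-\langle f\rangle\big|\le C\sqrt\gamma$;*

(ii) $|\partial_\ell\langle f\rangle|\le C$;

(iii) $\operatorname{Var}(f_1+\dots+f_m)\le Cm$.

*Proof.* Let $F=\sum_nf_n$. For small $\lambda$ the Hessian of $U+\lambda F$ is at least $\frac12\sum_kV''(r_k)(DX)_k^2$. Its ground state is log-concave as in Lemma 3.1(a), and (3.4) holds for it with a factor $2$. The second derivative of its energy is therefore at least $-CN$. So

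$$\langle H+\lambda F\rangle_\Phi\ge E_N+\lambda\langle F\rangle-C\lambda^2N,$$

which gives (i). For (ii), use

$$\ell\,\partial_\ell\langle F\rangle=\Big\langle\sum_kr_k\frac{\partial F}{\partial r_k}\Big\rangle-2\operatorname{Cov}(F,\omega)$$

with (3.4) and (3.7). For (iii), use $2\operatorname{Var}G\le\|\nabla G\|\,\|\mathbf L^{-1}\nabla G\|$ and (3.4). ∎

## 4. Thermodynamic limit and locality

Let $N\to\infty$ with $\ell=\ell_N\to\ell_0$. Call a sequence of functions $F=F^{(N)}$ *local* if for every $\delta>0$ there is $f\in\mathcal D$ with $\limsup_N\|F-f\|\le\delta$.

By Lemma 3.2 and (3.2), the sequences $U_0$, $\partial_0U$ and $\partial_0S$ are local. The product of a local sequence and a bounded local sequence is local. Squares of local sequences are uniformly integrable. Hence approximation in $L^1$ suffices for a sequence dominated by a local one.

**Lemma 4.1.** *The limit $e(\ell_0)$ exists. The measures $\nu_N$ converge to a stationary ergodic law $\nu$ depending only on $\ell_0$. The sequence $b_0$ is local, with a limit $\beta\in L^2(\nu)$ determined by $\nu$, and*

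$$e(\ell_0)=\tfrac12\nu(\beta^2)+\nu(U_0).\tag{4.1}$$

*For every $\delta>0$ and all large $m$, there is a smooth convex translation invariant function $\Psi(x_1,\dots,x_m)$, with bounded Hessian, such that*

$$\limsup_N\sum_{j=1}^m\|b_j-\partial_j\Psi\|^2\le\delta m.\tag{4.2}$$

*Proof.* First take $\ell_N=\ell_0$. Choose a subsequence along which $e_N$ tends to its lower limit $e_*$, $\nu_N\to\nu$, and $\langle b_0f\rangle\to\nu(\beta f)$ for all $f\in\mathcal D$. The law $\nu$ is stationary, has log-concave marginals, and is ergodic by Lemma 3.3(iii). The relation $\nu(\partial_0f)=2\nu(\beta f)$ determines $\beta$. Since $e_N=\frac12\|b_0\|^2+\langle U_0\rangle$, we have $\frac12\nu(\beta^2)+\nu(U_0)\le e_*$.

Let $e^{-2\Theta_m}$ be the density of $(r_1,\dots,r_{m-1})$ under $\nu$. Then $\Theta_m$ is convex. For $1\le j\le m$, the function $\beta_j^m=\partial_j\Theta_m$ is the conditional expectation of $\beta_j$ given these gaps.

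Choose $\theta\in C_c^\infty(1,2)$ with $\int\theta^2=1$. Regard $e^{-\Theta_m}\theta(r_m)$ as a mixture of $m$-particle states on rings of length $L'=r_1+\dots+r_m$. The pairs separated by the gap $r_m$ contribute at most $C\sum_kk^{1-s}$ to its energy. The function $E_m$ is convex, and $L'$ has mean $m\ell_0+O(1)$. Therefore

$$me_m(\ell_0)-C\le\mathbb E\,E_m(L')\le\frac12\sum_{j=1}^m\nu\big((\beta_j^m)^2\big)+m\nu(U_0)+C\le me_*+C.$$

It follows that $e_m(\ell_0)\to e_*$ and that all these inequalities are sharp up to $o(m)$. This proves (4.1) and

$$\sum_j\nu\big((\beta_j-\beta_j^m)^2\big)=o(m).$$

It also shows that the trial states have mean excess energy $o(m)$. Since $L'/m\to\ell_0$ in probability, Lemma 3.3(i) and (ii) give $\nu_m(f)\to\nu(f)$ along all $m$, for any $\ell_m\to\ell_0$. Then $\|b_0\|^2\to\nu(\beta^2)$ by (4.1). Hence $\|b_0-f\|^2\to\nu((\beta-f)^2)$ for $f\in\mathcal D$, and $b_0$ is local.

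The gradients of the Moreau envelopes of $\Theta_m$ converge almost everywhere to $\nabla\Theta_m$ and are dominated by it. Mollifying one such envelope gives $\Psi$. ∎

Every local sequence now has a limit in $L^2(\nu)$, and inner products of local sequences converge.

**Lemma 4.2.** *Let $\eta,\delta>0$ and let $h$ be local. There is $f\in\mathcal D_0$ with $\limsup_N\|(\eta+\mathcal L)f-h\|\le\delta$. If $|h|\le B$, one can take $|f|\le2B/\eta$.*

*Proof.* We may assume $h\in\mathcal D$, at the price of doubling its bound. Take $\Psi$ from (4.2), with $\delta'$ in place of $\delta$, and let $dY=-\nabla\Psi(Y)\,dt+dB$ on $\mathbb R^m$. For the $m-O(1)$ indices $i$ such that $h_i$ depends only on $r_1,\dots,r_{m-1}$, put

$$f^i=\int_0^\infty e^{-\eta t}\,\mathbb E\,h_i(Y_t)\,dt,$$

a smooth bounded function of the starting point. Since $\Psi$ is convex, the stochastic flow is a contraction. So the matrix $(\partial_jf^i)$ has operator norm at most $C/\eta$, with $C$ independent of $m$ and $\Psi$. We have

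$$(\eta+\mathcal L)f^i-h_i=\sum_j(b_j-\partial_j\Psi)\,\partial_jf^i.$$

The squared norms of these errors sum to at most $C\delta'm/\eta^2$ in the limit. Translate each $f^i$ back by $i$ and average. The result has squared error at most $C\delta'/\eta^2$.

Finally, multiply by a cutoff in each of the finitely many variables. By Lemma 3.2 and $\langle b_0^4\rangle\le C$, the additional error can be made arbitrarily small, uniformly in $N$. ∎

Thus $(\eta+\mathcal L)^{-1}$ preserves locality, with approximation in the graph norm of $\mathcal L$. Apply this to $b_0=(1+\mathcal L)^{-1}(b_0+\partial_0U)$. Since $\|\nabla F\|^2=2\langle F\mathcal LF\rangle$, every $M_{0j}$ is local.

By (3.6), the tail sums in (3.5) are dominated by a local sequence. They are therefore also small in $L^2$ as $m\to\infty$, uniformly for large $N$.

The $n_{0l}$ are local too. Indeed, $n_{0j}$ is monotone in $j$, sums to zero, and its oscillation over $|j|>m$ has mean $O(1/m)$. So $\limsup_N\langle|n_{0j}|\rangle\to0$ as $|j|\to\infty$. Now use $n_{0l}=n_{ml}+\sum_{i=1}^mM_{il}$ and (3.6). In particular every $A_{l0}$ is local.

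We identify a function $y$ with the vector field $(y_j)$ of its translates. The operator $\mathbf L$ preserves such fields, and $(\mathbf Ly)_0=\mathcal Ly+\sum_jM_{0j}y_j$.

**Lemma 4.3.** *Let $\eta,\delta>0$ and let $h$ be local. There is $y\in\mathcal D_0$ with $\limsup_N\|((\eta+\mathbf L)y)_0-h\|\le\delta$. In particular, $(\eta+\mathbf L)^{-1}$ preserves locality.*

*Proof.* Assume $h\in\mathcal D$, with $|h|\le B$. Choose a banded, translation covariant matrix $\tilde M$ with entries in $\mathcal D$, nonpositive off the diagonal and with zero row sums, such that

$$\limsup_N\Big\|\sum_j|M_{0j}-\tilde M_{0j}|\Big\|\le\delta'.$$

Let $k\ge\sup\tilde M_{00}$. The matrix $k-\tilde M$ has nonnegative entries and row sums $k$. Iterating

$$\tilde y=(\eta+k+\mathcal L)^{-1}\big(h+(k-\tilde M)\tilde y\big)$$

therefore converges in the supremum norm, uniformly in $N$. The solution is local and satisfies $|\tilde y|\le B/\eta$. Lemma 4.2 gives $y\in\mathcal D_0$ approximating $\tilde y$ in the graph norm of $\mathcal L$, with $|y|\le2B/\eta$. Both terms in

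$$(\eta+\mathbf L)y-h=(\eta+\mathcal L+\tilde M)(y-\tilde y)+(M-\tilde M)y$$

can then be made small. ∎

## 5. Compressibility from local rearrangements: Proof of Theorem 2.1

The next proposition excludes additional slow modes that couple to compression.

**Proposition 5.1.** *For every $\delta>0$ there is $y\in\mathcal D_0$ with $\limsup_NN^{-1}\|\mathbf Ly+\nabla\omega\|^2\le\delta$.*

*Proof.* Lemma 4.3, used twice, lets us choose $y$ so that $\mathbf Ly$ is close to

$$-\mathbf L(\eta+\mathbf L)^{-2}\nabla S=-\mathbf L^2(\eta+\mathbf L)^{-2}\nabla\omega.$$

Since $0\le1-\mathbf L^2(\eta+\mathbf L)^{-2}\le2\eta(\eta+\mathbf L)^{-1}$, it suffices to prove

$$\lim_{\eta\to0}\limsup_NN^{-1}\big\|\eta(\eta+\mathbf L)^{-1}\mathbf L^{-1}\nabla F\big\|^2=0\tag{5.1}$$

for $F=S$. By (3.2) and (3.4), truncating the range of $S$ and cutting off small and large gaps changes this expression arbitrarily little. So we may take $F=\sum_nf_n$ with $f\in\mathcal D$.

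Define $F^\eta=\eta(\eta+\mathcal L)^{-1}F$ on rings of every length, and put

$$g_k=\frac{\partial F}{\partial r_k},\qquad g_k^\eta=\frac{\partial F^\eta}{\partial r_k}.$$

Since $\nabla F^\eta=\eta(\eta+\mathbf L)^{-1}\nabla F$, by (3.4) it is enough to show that $g_0^\eta$ is close to a constant.

*Step 1: $g^\eta$ is bounded.* Run two copies of the diffusion $dx=-b\,dt+dB$ with the same noise, from gap vectors $r\le r'$. By Lemma 3.1(c) they stay ordered, and each total length is conserved. Therefore

$$|F^\eta(r')-F^\eta(r)|\le\sup|g_0|\sum_k(r_k'-r_k),$$

so $|g_k^\eta|\le\sup|g_0|$.

*Step 2: $g^\eta$ is local.* Differentiating $(\eta+\mathcal L)F^\eta=\eta F$ in $r_k$ gives

$$(\eta+\mathcal L)g_k^\eta+(A^Tg^\eta)_k=\eta g_k,\qquad (A^Tg^\eta)_k=\sum_{l\ne k}|A_{lk}|\,(g_k^\eta-g_l^\eta).\tag{5.2}$$

The differences $g_{j-1}^\eta-g_j^\eta=\partial_jF^\eta$ are local by Lemma 4.3, and they are bounded. The $A_{l0}$ are local and have small tails. Hence $(A^Tg^\eta)_0$ is local, and so is $g_0^\eta$ by Lemma 4.2. By (3.4) we also have

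$$\|g_1^\eta-g_0^\eta\|\le\eta N^{-1/2}\|\mathbf L^{-1}\nabla F\|\le C\eta.\tag{5.3}$$

*Step 3: a weighted inequality.* By (3.8), Lemma 3.1(c) and Kato's inequality, $(\mathcal L+A)|z|\le0$ weakly in each component. The columns of $A$ sum to zero, so these nonpositive measures have total mass zero and vanish. Thus

$$\tfrac12\langle\nabla|z_k|\cdot\nabla h\rangle+\langle(A|z|)_k\,h\rangle=0\tag{5.4}$$

for bounded $h$ with $\nabla h\in L^2$.

Put $c_\eta=\langle g_0^\eta\rangle$ and $G_k=g_k^\eta-c_\eta$. Multiply (5.2) by $|z_k|G_k$, sum over $k$ and integrate. We have

$$\langle|z_k|G_k\mathcal LG_k\rangle\ge\tfrac14\langle\nabla|z_k|\cdot\nabla G_k^2\rangle,\qquad G_k(A^TG)_k\ge\tfrac12(A^TG^2)_k.$$

The first inequality follows by integrating by parts with $\min(|z_k|,n)$ and letting $n\to\infty$. By (5.4), the two lower bounds together contribute zero. Hence

$$\langle|z_0|G_0^2\rangle\le\langle|z_0|G_0(g_0-c_\eta)\rangle.\tag{5.5}$$

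*Step 4: the limit.* The sequence $|z_0|$ is bounded in $L^{3/2}$. Along a subsequence it has a weak limit $\bar z\ge0$ in $L^{3/2}(\nu)$, with $\nu(\bar z)\ge\ell_0$. Let $\bar G^\eta$ be the limit of the local sequence $G_0$. Inequality (5.5) passes to the limit.

The functions $\bar G^\eta$ are uniformly bounded and have mean zero. By (5.3), their weak-* limit points as $\eta\to0$ are translation invariant. Ergodicity gives $\bar G^\eta\to0$ weak-*, and then (5.5) gives $\nu(\bar z(\bar G^\eta)^2)\to0$.

By (5.3), the same holds with $\bar z$ replaced by any fixed translate. Averages of these translates converge in $L^1(\nu)$ to the positive constant $\nu(\bar z)$. Hence $\nu((\bar G^\eta)^2)\to0$. With (3.2) and (3.4), this proves (5.1). ∎

We now translate this into a statement about energies. For a state $\Phi$ and a field $Z$, let $\Phi_\lambda$ be the unitary image of $\Phi$ under $x\mapsto x+\lambda Z(x)$. Its energy is

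$$\frac12\int\Big|(1+\lambda\nabla Z)^{-T}\Big(\nabla\Phi-\tfrac12\Phi\,\nabla\log\det(1+\lambda\nabla Z)\Big)\Big|^2+\int U(x+\lambda Z)|\Phi|^2.\tag{5.6}$$

Write $Q_Z[\Phi]$ for the second derivative of (5.6) at $\lambda=0$.

Take $Z_i=x_i+y_i$ with $y\in\mathcal D_0$. Both $y_i$ and $y_{i+1}$ vanish for small $r_i$, so $|Z_j-Z_i|\le C(x_j-x_i)$. For small $\lambda$ the map therefore preserves the ordering, and sends the ring of length $L$ to that of length $(1+\lambda)L$.

Substitute $\nabla\Omega=-b\Omega$ in (5.6). The kinetic part of $Q_Z[\Omega]/N$ is the expectation of a quadratic polynomial in finitely many $b_j$, with coefficients in $\mathcal D$. By Lemma 4.1 and (3.2), $Q_Z[\Omega]/N$ converges to a number $q(y)$ depending only on $y$ and $\nu$.

After rescaling to length $L$, the first-order change of $\Omega$ under this map is $\zeta\Omega$, where $\zeta=y\cdot b-\frac12\operatorname{div}y$. Comparison with the true ground state of $H_\lambda$ gives

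$$Q_Z[\Omega]-N\ell^2e_N''=\|\nabla(\zeta+\omega)\|^2.$$

For $f\in C_c^\infty$,

$$\langle\nabla\zeta\cdot\nabla f\rangle=2\langle\zeta\,\mathcal Lf\rangle=\langle y\cdot\nabla\mathcal Lf\rangle=\langle\mathbf Ly\cdot\nabla f\rangle.$$

So $\nabla\zeta$ is the orthogonal projection of $\mathbf Ly$ onto gradients, and

$$0\le Q_Z[\Omega]-N\ell^2e_N''\le\|\mathbf Ly+\nabla\omega\|^2.$$

By Proposition 5.1, $\ell_N^2e_N''(\ell_N)\to\inf_{y\in\mathcal D_0}q(y)$ for every sequence $\ell_N\to\ell_0$. As $\ell_0$ is arbitrary, $e_N''$ converges locally uniformly to a continuous function. Since $e_N\to e$ and $e_N''\ge c$, Theorem 2.1 follows. We have also shown that

$$v^2=\inf_{y\in\mathcal D_0}q(y).\tag{5.7}$$

## 6. Evolution following the quench: Proof of Theorems 2.2 and 2.3

From now on $L=N\ell_0$, and $\kappa=\varepsilon''(\rho_0)=v^2/\rho_0=\pi v/K$. For Riemann integrable $h,u$ with $\int h=0$, Lemma A.1 and Theorem 2.1 give, as $\lambda\to0$,

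$$\lim_N\frac1L\inf\operatorname{spec}\Big(H-\lambda\!\int_0^L\!\big[h(\tfrac xL)\rho(x)+u(\tfrac xL)j(x)\big]dx\Big)=\varepsilon(\rho_0)-\lambda^2\!\int\!\Big(\frac{h^2}{2\kappa}+\frac{\rho_0u^2}2\Big)+o(\lambda^2).\tag{6.1}$$

### A. Deforming a state of low energy

For smooth $\varphi$ on $\mathbb R/\mathbb Z$ and $y\in\mathcal D_0$, put

$$Z_i=L\varphi(x_i/L)+\varphi'(x_i/L)\,y_i,\qquad G=\tfrac12\sum_i\{Z_i,p_i\}.$$

This field commutes with relabeling, so it acts on the fermionic states of the ring.

**Lemma 6.1.** *Given $\varphi$ and $\delta>0$, there are $y$, $\gamma>0$ and $C$ with the following property. If $N$ is large, $|\lambda|$ is small and $\langle H\rangle_\Phi\le E_N+\gamma N$, then*

$$\langle H\rangle_{\Phi_\lambda}\le\langle H\rangle_\Phi-\lambda\langle i[H,G]\rangle_\Phi+\frac{\lambda^2}2\Big(v^2\Big\langle\sum_i\varphi'(x_i/L)^2\Big\rangle_\Phi+\delta N\Big)+C|\lambda|^3N.$$

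*Proof.* The matrix $\nabla Z$ is banded, its entries and their derivatives are bounded, and $|Z_j-Z_i|\le C(x_j-x_i)$. So (5.6) has a second-order Taylor expansion with remainder $O(|\lambda|^3(N+\langle H\rangle_\Phi))$. Its first-order coefficient is $-\langle i[H,G]\rangle_\Phi$. By (5.7), it remains to prove

$$Q_Z[\Phi]=q(y)\Big\langle\sum_i\varphi'(x_i/L)^2\Big\rangle_\Phi+o(N)\tag{6.2}$$

for every sequence of states with $\langle H\rangle_\Phi=E_N+o(N)$.

By Lemma 3.3(i), for $f\in\mathcal D$,

$$\frac1N\sum_j\int|(\partial_j+f_j)\Phi|^2=\frac2N\langle T\rangle_\Phi+\nu(f^2-2\beta f)+o(1).\tag{6.3}$$

Hence $\liminf\langle T\rangle_\Phi/N\ge\frac12\nu(\beta^2)$. Approximating $U_0$ from below by elements of $\mathcal D$ gives $\liminf\langle U\rangle_\Phi/N\ge\nu(U_0)$. By (4.1), both quantities converge to these bounds. In particular, (6.3) tends to $\nu((\beta-f)^2)$.

In the kinetic part of $Q_Z[\Phi]$ we may therefore replace $\partial_j\Phi$ by $-f_j\Phi$. The error per particle is arbitrarily small if $f$ is close to $\beta$. In the potential part, each pair contributes at most $CV(x_j-x_i)$. Since $\langle U\rangle_\Phi/N\to\nu(U_0)$, we may likewise truncate the range and cut off small and large gaps.

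Each remaining term involves particles at bounded distance, on which $\varphi'(\cdot/L)$ is constant up to $O(1/L)$. We are left with

$$\Big\langle\sum_i\varphi'(x_i/L)^2k_i\Big\rangle_\Phi,$$

where $k\in\mathcal D$ and $\nu(k)$ is arbitrarily close to $q(y)$. Replacing $k$ by $\bar k=(k_1+\dots+k_m)/m$ changes this sum by $O(m)$. By Lemma 3.3(i) and (iii), the average over sites of $\langle(\bar k_i-\nu(k))^2\rangle_\Phi$ has a limit of order $1/m$. Letting $m\to\infty$ proves (6.2). ∎

### B. Density and current

Fix a small $\mu>0$. The kinetic energy is $O(L)$ at all times. By the Lieb–Thirring inequality $R_L$ is bounded in $L^3$, and by the Cauchy–Schwarz inequality $I_L$ is bounded in $L^{3/2}$. Tested against smooth functions, both are uniformly Lipschitz in $\tau$. This follows from the continuity equation and from $|\langle i[H,G]\rangle|\le CN$ for $y=0$.

Along subsequences they therefore converge weakly, for all $\tau$, to functions $\mu R^\mu$ and $\mu I^\mu$ with

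$$\partial_\tau R^\mu+\partial_xI^\mu=0.$$

It suffices to show that any such limits converge weakly to (2.3) as $\mu\to0$.

Let $\mathcal E$ be the limit of the conserved quantity $\langle H\rangle/L$. Optimizing over $h$ and $u$ in Lemma A.1 gives, at every $\tau$,

$$\int\Big[\varepsilon(\rho_0+\mu R^\mu)+\frac{(\mu I^\mu)^2}{2(\rho_0+\mu R^\mu)}\Big]dx\le\mathcal E.\tag{6.4}$$

The same lemma gives the energy of the initial state. Together with (6.4), it shows that the initial density minimizes $\int(\varepsilon(\rho)-\mu W\rho)$ at fixed mass. The initial wave function is real. Hence

$$R^\mu(\cdot,0)\to W/\kappa,\qquad I^\mu(\cdot,0)=0,\qquad \mathcal E=\varepsilon(\rho_0)+\frac{\mu^2}{2\kappa}\int W^2+o(\mu^2).\tag{6.5}$$

Now $\varepsilon''>0$, and $\varepsilon(\rho)\ge\pi^2\rho^3/6$ by comparison with free fermions. So (6.4) and (6.5) bound $R^\mu$ in $L^2$ and $I^\mu$ in $L^{4/3}$, uniformly in $\mu$ and $\tau$.

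Fix $\varphi$ and $\delta$. For small $\mu$, Lemma 6.1 applies to the evolving state $\Phi$ at all times. To $\Phi_\lambda$ apply the lower bound (6.1), with $h=-v^2\varphi'$ and $u=0$. We have

$$\frac1L\Big\langle\sum_ih(x_i/L)\Big\rangle_{\Phi_\lambda}\to\int(\rho_0+\mu R^\mu)\,h(x+\lambda\varphi)\,dx,$$

and the right side equals

$$-\mu v^2\!\int\!\varphi'R^\mu+\lambda\rho_0v^2\!\int\!\varphi'^2+O(|\lambda|\mu+\lambda^2).$$

Also $\langle i[H,G]\rangle_t=d\langle G\rangle_t/dt$, and $\langle G\rangle_{\tau L}=L^2\int\varphi I_L\,dx+O(L)$. The rearrangement $y$ thus disappears from the first-order term after integration over a macroscopic time.

The terms proportional to $\lambda^2\rho_0v^2\int\varphi'^2$ have coefficient $\frac12$ from Lemma 6.1, $-1$ from the last display, and $\frac12$ from (6.1). They cancel. Integrating over $[\tau_1,\tau_2]$ and letting $N\to\infty$, we obtain

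$$\lambda\mu\Big(\Big[\int\varphi I^\mu\Big]_{\tau_1}^{\tau_2}-v^2\int_{\tau_1}^{\tau_2}\!\!\int\varphi'R^\mu\Big)\le(\tau_2-\tau_1)\Big(C\mu^2+\lambda^2\big(\rho_0\delta+o(1)\big)\Big).$$

Here $C$ does not depend on $\delta$, and $o(1)\to0$ as $\lambda,\mu\to0$ at fixed $\delta$.

Choose $\lambda=\pm\mu/\sqrt\delta$. For small $\mu$, the bracket on the left is then at most $C\sqrt\delta\,(\tau_2-\tau_1)$ in absolute value. This gives equicontinuity in $\tau$ as $\mu\to0$. Since $\delta$ is arbitrary, every weak limit point satisfies

$$\partial_\tau R+\partial_xI=0,\qquad \partial_\tau I+v^2\partial_xR=0,\qquad R(\cdot,0)=\frac{KW}{\pi v},\qquad I(\cdot,0)=0.$$

The unique solution is (2.3).

Finally, $x\mapsto\int_0^\tau I_L(x,\tau')\,d\tau'$ has derivative $R_L(x,0)-R_L(x,\tau)$. By the $L^3$ bound as $N\to\infty$, and the $L^2$ bound as $\mu\to0$, weak convergence of this function implies uniform convergence in both limits. This proves Theorem 2.2.

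### C. Effective chemical potentials

Put $h=(a_++a_-)/2$ and $u=(a_+-a_-)/2v_F$. The wave equation conserves energy, so

$$\int\Big(\frac{\kappa R^2}2+\frac{I^2}{2\rho_0}\Big)=\frac1{2\kappa}\int W^2.$$

By (6.5) and Theorem 2.2,

$$\frac{\langle H[a]\rangle_{\tau L}/L-\varepsilon(\rho_0)}{\mu^2}\simeq\int\Big(\frac{\kappa R^2}2+\frac{I^2}{2\rho_0}-hR-uI\Big).$$

Subtract (6.1) with $\lambda=\mu$. What remains is

$$\int\Big(\frac{(h-\kappa R)^2}{2\kappa}+\frac{(\rho_0u-I)^2}{2\rho_0}\Big).$$

Since $2\kappa R=W^++W^-$, this is the expression in Theorem 2.3. ∎

## 7. Concluding remarks

For a Galilean invariant gas, a boosted ground state carries the current $(\mu_+-\mu_-)/2\pi$. The substance of Theorem 2.3 is that the dynamics produces such a state. To order $\mu^2$, all the energy released by the quench remains in the macroscopic flow. Theorem 2.2 shows in addition that the non-universal coefficient $K/2\pi$ is unchanged when the long-time limit precedes the small-bias limit.

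We have not proved the conjecture of [1] in full generality. The result is of first order in $\mu$, with no rate for the error. It concerns the joint limit $t=\tau L$, and does not determine the long-distance two-point function of the evolved state. Interaction quenches are not covered. The hypotheses (2.2) exclude bounded potentials, non-convex potentials and lattice models. On a non-integrable lattice one expects umklapp scattering eventually to relax the current, so the order of limits used here is probably special to momentum conserving systems.

## Appendix A. Local density approximation

Put $\varepsilon(0)=0$ and $P(m)=\sup_{\rho\ge0}(m\rho-\varepsilon(\rho))$.

**Lemma A.1.** *Let $h,u$ be Riemann integrable on $\mathbb R/\mathbb Z$, and put $m=h+u^2/2$. As $N=\rho_0L\to\infty$,*

$$\frac1L\inf\operatorname{spec}\Big(H-\int_0^L\big[h(\tfrac xL)\rho(x)+u(\tfrac xL)j(x)\big]dx\Big)\to\min_{\rho\ge0,\ \int\rho=\rho_0}\int\big(\varepsilon(\rho)-m\rho\big)=\max_c\Big(c\rho_0-\int P(c+m)\Big).$$

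*Proof.* The last equality is convex duality.

For the lower bound, complete the square and use the diamagnetic inequality on ordered configurations. This reduces the problem to $u=0$, with $m$ in place of $h$. Cover the ring by finitely many arcs of lengths $l_aL$, overlapping by $\delta L$. Apply the IMS localization formula to each particle, at a total cost $O(N/(\delta L)^2)$. Drop the interaction between particles assigned to different arcs.

The $n$ particles in arc $a$ can be regarded as living on a ring of length $l=(l_a+\delta)L$. The added interactions are $O(N^2(\delta L)^{-s})=o(1)$. Their energy is thus at least

$$E_n(l)-o(1)\ge l\,\varepsilon(n/l)-o(L),$$

uniformly in $n\le N$. Here we used the locally uniform convergence of $e_n$ and the fact that $\varepsilon(\rho)\to0$ as $\rho\to0$. Let $m_a$ be the supremum of $m$ on the arc. Subtracting $n(c+m_a)$ leaves at least $-lP(c+m_a)-o(L)$. Sum over $a$, let $\delta\to0$, and refine the cover.

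For the upper bound, approximate the minimizer by a positive step function. On an arc of length $lL$ with density $\rho$, place $n=\rho lL+O(1)$ particles in the state $\Omega(r)\theta(x_1)$. Here $\Omega$ is the $n$-particle ground state on a ring of length $lL-2$, and $\theta$ is a normalized bump of unit width at the left end of the arc. This state has energy at most $E_n(lL-2)+C$. By Lemma 3.2 and Jensen's inequality, the interaction between arcs is $O(1)$. Multiply by $\exp\big(i\sum_j\int^{x_j}u(x/L)\,dx\big)$ on each arc, antisymmetrize, and refine the step function. ∎
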